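# Universality of the exponent 5/2 for planar triangulations with bounded degrees or weak local interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Tutte's asymptotic form $C\rho^{-n}n^{-5/2}$ for the number of planar triangulations survives every sufficiently weak local interaction. This covers weights on vertex degrees, finite-range potentials, and arbitrary bounded spin interactions at high temperature. It also covers the hard constraint that all degrees be at most $D$, for every large $D$. For these models we obtain a local limit, central limit theorems, and the area law of the Brownian disc. In particular, we prove for all large $D$ the conjecture of Benjamini and Schramm that uniform triangulations of maximum degree at most $D$ have a distributional limit. The generating functions involved need not be algebraic.

## 1. Introduction

A *triangulation* is a planar map without loops or multiple edges whose faces are all triangles. Tutte [22] showed that the number of rooted triangulations with $n$ vertices is asymptotic to $c\,(256/27)^n n^{-5/2}$. The exponent $5/2$ is believed to be insensitive to local changes of the model. Bernardi [2] points out that the standard methods become ineffective as soon as vertex degrees and face degrees are constrained together.

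### Previous results

* **Lower bounds on degrees.** Gao and Wormald [15] and Bernardi [2] found algebraic generating functions for families of triangular maps of minimum degree 3, 4 or 5, the last away from the root edge. Bousquet-Mélou [5, Question 7.3] asks when such doubly constrained families are algebraic.
* **Upper bounds on degrees.** Benjamini and Schramm [3, Conjecture 3.1] conjectured that uniform triangulations of maximum degree at most $D$ have a distributional limit for each $6\le D\le\infty$. The case $D=6$ is elementary, and Angel and Schramm [1] proved the case $D=\infty$. To my knowledge, neither the limit nor the counting exponent was known for any finite $D\ge7$. In physics, universality under degree weights is supported by solutions for special weights [19] and by simulations [6].
* **Spin systems.** Exponents are known for particular solvable models, such as the Ising model; see [5].
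* **General theorems.** The exponent $5/2$ holds for positive catalytic equations of first order (Drmota, Noy and Yu [12]) and of any finite order (Contat and Curien [9]). Drmota and Hainzl [10] treat certain perturbations of finite order, which count patterns that cannot overlap themselves.
* **Overlapping patterns.** Central limit theorems were proved for other classes of maps in [11, 18]. They use moments of order $\sqrt n$, for which only pairwise overlaps matter. They do not give asymptotics at a fixed nonzero interaction strength.

At a fixed interaction strength, overlaps of every size contribute. The catalytic equation then has infinite order, and its coefficients can have either sign. We analyse this equation.

### Results

Let $S$ be a set of vertices of a map $M$. Write $d(S)=\sum_{v\in S}\deg v$, and let $N_j(S)$ be the set of vertices within distance $j$ of $S$. The *star* $\mathrm{St}(S)$ is the submap formed by the boundaries of all faces incident to a vertex of $S$.

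Fix a *range* $R\ge0$. Let $c(S)$ be the least number of balls $N_j(v)$, with $0\le j\le R$, whose union is $S$. Thus $c(S)\le|S|$.

An *interaction* $w$ assigns a complex number $w(S)$ to each nonempty connected vertex set $S$ of each triangulation. This number depends only on the isomorphism class of $(\mathrm{St}(S),S)$. The interaction is *$\varepsilon$-small* if
$$|w(S)|\le \varepsilon^{c(S)}e^{\varepsilon d(S)}\quad\text{for all }S.$$
For any vertex set $A$, let $w(A)$ be the product of $w$ over the connected components of $A$, with $w(\emptyset)=1$. Define
$$W(M)=\sum_A w(A),\qquad Z_n(w)=\sum_M W(M),$$
where $A$ ranges over the vertex sets of $M$, and $M$ over the rooted triangulations with $n$ vertices.

**Theorem 1.** *For each $R$ there is $\varepsilon>0$ such that, uniformly over all $\varepsilon$-small interactions,*
$$Z_n(w)=C(w)\,\rho(w)^{-n}\,n^{-5/2}\,\bigl(1+O(1/n)\bigr).$$
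*The functions $C$ and $\rho$ are nonzero and holomorphic in $w$, and $\rho(0)=27/256$.*

Holomorphy refers to the norm in §5.1. Call $g(M,v)$ a *local function of range $R$* if it depends only on $(\mathrm{St}(N_R(v)),v)$. By Lemma 5, the theorem applies to the following weights $W(M)$ when $\gamma$ is small and $q$ is large:

* $\prod_v(1+g(M,v))$, for any such $g$ with $|g(M,v)|\le\gamma e^{\gamma\deg v}$;
* $\int\prod_{\text{edges }xy}k(\sigma_x,\sigma_y)\prod_x\nu(d\sigma_x)$, for any probability measure $\nu$ and symmetric measurable kernel with $|k-1|\le\gamma$;
* $q^{-n}$ times the number of proper $q$-colourings of $M$.

**Theorem 2.** *For each $R$ there is $\varepsilon>0$ with the following property. Let $w$ be real and $\varepsilon$-small, with $W\ge0$. Let $M_n$ be a random rooted triangulation with $n$ vertices and law proportional to $W$.*

1. *Seen from a uniform vertex, $M_n$ converges locally in distribution. The limit is infinite and almost surely recurrent.*
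2. *Let $\psi$ be a real local function of range $R$ with $\psi(M,v)=O(\deg v)$. There are constants $m$ and $\sigma^2\ge0$ such that $n^{-1/2}\bigl(\sum_v\psi(M_n,v)-mn\bigr)$ converges in law to $\mathcal N(0,\sigma^2)$.*
3. *Suppose also that the disc weights $W^\circ$ of §3 are nonnegative. Give each triangulation $M$ of the $p$-gon probability proportional to $\rho(w)^{i(M)}W^\circ(M)$, where $i(M)$ counts inner vertices. For some $\kappa(w)>0$, the variable $i(M)/(\kappa p^2)$ converges in law, as $p\to\infty$, to the density $(2\pi)^{-1/2}x^{-5/2}e^{-1/(2x)}$ on $(0,\infty)$.*

The law in part 3 is the area law of the free Brownian disc [4]. At $w=0$, part 2 covers the number of occurrences of any triangulated polygon, whether or not it can overlap itself.

**Theorem 3.** *There is $D_0$ such that, for every $D\ge D_0$, the number of rooted triangulations with $n$ vertices and maximum degree at most $D$ is*
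$$C_D\,\gamma_D^{\,n}\,n^{-5/2}\bigl(1+O(1/n)\bigr),$$
*where $C_D>0$, and $\gamma_D\to256/27$ as $D\to\infty$. The number of isomorphism classes is asymptotic to $\frac1{12}C_D\gamma_D^{\,n}n^{-7/2}$. A uniform isomorphism class, seen from a uniform vertex, has a distributional limit.*

These results cannot in general be obtained by finding an algebraic equation.

**Proposition 4.** *Count rooted triangulations with weight $z$ per vertex and an extra weight $y$ per vertex of degree different from 6. The resulting series $Z(z,y)$ is not D-finite. For every transcendental number $y_0$, the series $Z(z,y_0)$ is not algebraic over $\mathbb C(z)$.*

Some smallness assumption is necessary, since for $D=6$ the count grows only polynomially [21]. I have not computed $D_0$, and the cases $7\le D<D_0$ remain open. No metric scaling limit is claimed.

### Method

We combine the polymer expansions of statistical mechanics with Tutte's root-edge decomposition. As in [2], boundary vertices are left unconstrained. A peeling argument in the spirit of [1] shows that the resulting equation converges slightly beyond the critical point.

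We then leave one scalar unknown free and solve for all the others in a Banach algebra. Related eliminations appear in [10, 13]. What remains is a family of plane curves unfolding a cusp. Such a family is stable under perturbation, and this fixes the exponent.

## 2. Small interactions

**Lemma 5.** *Let $\gamma,\varepsilon>0$ be sufficiently small and $q$ sufficiently large.*

(a) *If $g$ is local of range $R$ and $|g|\le\gamma e^{\gamma\deg v}$, then $\prod_v(1+g(M,v))$ comes from a $2\sqrt\gamma$-small interaction.*

(b) *Suppose instead that $g$ has any range $R'$, that $|g|\le\gamma$, and that $g(M,v)=0$ whenever $|N_{R'}(v)|>b$. Then this product comes from an interaction that is $\gamma^{1/(2b)}$-small with respect to the range $R$.*

(c) *The spin and colouring weights above come from interactions that are $8\sqrt\gamma$-small and $8/\sqrt q$-small respectively.*

(d) *If $w$ and $w'$ are $\varepsilon$-small, then $WW'$ comes from a $(2R+4)\sqrt\varepsilon$-small interaction.*

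*Proof.* Each set function defined below is multiplicative over components and is determined by their stars.

(a) Put $w(A)=\sum_{J:\,N_R(J)=A}\prod_{v\in J}g(M,v)$. Each $J$ contributing to $w(S)$ has $|J|\ge c(S)$. Hence
$$|w(S)|\le e^{\gamma d(S)}\gamma^{c(S)/2}(1+\sqrt\gamma)^{|S|},$$
and $|S|\le d(S)$.

(b) Use the same definition with $R'$. Now each contributing $J$ has $|J|\ge|S|/b\ge c(S)/b$.

(c) Expand $\prod(1+(k-1))$ over sets of edges. Let $w(A)$ collect the edge sets whose set of endpoints is exactly $A$. For $A=S$ there are at most $2^{3|S|}$ of them. Each has at least $|S|/2$ edges and at most $|S|/2$ components. Its contribution therefore has modulus at most $\gamma^{|S|/2}$ for spins and $q^{-|S|/2}$ for colourings.

(d) Put $w''(A)=\sum_{B\cup B'=A}w(B)w'(B')$. The function $c$ is subadditive, and is additive over components. There are at most $(R+1)|S|$ balls inside $S$, so
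$$|w''(S)|\le e^{2\varepsilon d(S)}\varepsilon^{c(S)/2}\Bigl(\sum_{B\subseteq S}\varepsilon^{c(B)/2}\Bigr)^2\le e^{2\varepsilon d(S)}\varepsilon^{c(S)/2}(1+\sqrt\varepsilon)^{2(R+1)|S|}.\qquad\square$$

## 3. An exact equation

For $p\ge3$, a *$p$-disc* is a rooted simple planar map whose outer face is bounded by a $p$-cycle and whose other faces are triangles. The unique 2-disc is a single edge. Rooted triangulations are the 3-discs, where we allow the triangle itself.

Set $w=0$ on any star that occurs in no triangulation. Let $W^\circ(M)=\sum_Aw(A)$, where $A$ now ranges over sets of *inner* vertices. In the bounded-degree model, for example, $W^\circ$ is the indicator that all inner vertices have degree at most $D$. Define
$$T_p(z)=\sum_{p\text{-discs }M}z^{i(M)}W^\circ(M),\qquad T=\sum_{p\ge2}T_p(z)u^{p-2}.$$
For $f=\sum f_ju^j$, write $\Delta f=(f-f_0)/u$.

### 3.1 Holes and shapes

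**Lemma 6.** *Let $M$ be a $p$-disc with $p\ge3$. Let $S$ be a connected set containing a boundary vertex, and let $\Pi=\mathrm{St}(S)$, rooted as $M$ is. Call the faces of $\Pi$ not incident to $S$ holes. Every hole is bounded by a cycle. The discs with the given $(\Pi,S)$ are obtained bijectively by filling each hole with an arbitrary disc of the same perimeter.*

*Proof.* The faces incident to $S$, which include the outer face, are bounded by cycles and are connected to one another through shared edges. So $\Pi$ is 2-connected, and its faces are bounded by cycles.

It remains to check that every filling gives a simple map. No loop can arise. Suppose there are two parallel edges. One of them is not in $\Pi$, so their endpoints are not in $S$. The connected set $S$, and with it every face incident to $S$, lies on one side of this 2-cycle. Every edge of $\Pi$ borders such a face, so the other side has no edge of $\Pi$ in its interior. That side therefore lies in a single hole. Both edges then belong to the disc filling that hole, which is impossible. $\square$

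Now suppose that the root vertex $o$ is the only boundary vertex in $S$. Let $\pi$ be the boundary path that remains when $o$ is removed. Let $\Pi^\circ$ be the union of the boundaries of the *inner* triangles incident to $S$. It is again 2-connected.

Let $x_0,\dots,x_j$ be the vertices of $\pi$ that lie in $\Pi^\circ$, in order. They include both ends of $\pi$. By planarity they occur in the same order on the outer cycle of $\Pi^\circ$. Call
$$\sigma=(\Pi^\circ,S,o,x_0,\dots,x_j)$$
the *shape*. It has the following parameters:

* $k_i\ge1$, the length of the part of the outer cycle of $\Pi^\circ$ from $x_{i-1}$ to $x_i$;
* $p_h$, the perimeters of the inner faces $h$ of $\Pi^\circ$ not incident to $S$;
* $n(\sigma)\ge1$, the number of vertices of $\Pi^\circ$ other than $x_0,\dots,x_j$.

The disc is recovered from its shape in two steps. First fill each face $h$ with a $p_h$-disc. Then, for each $i$, glue a $(k_i+\ell_i)$-disc along $k_i$ consecutive boundary edges to the $i$-th part of the outer cycle, where $\ell_i\ge1$. When $k_i=\ell_i=1$ nothing is added. The path $\pi$ then has length $\sum\ell_i$.

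All these choices are free, because the 2-cycle argument of Lemma 6 applies unchanged with $\Pi^\circ$ in place of $\Pi$.

Each edge counted by some $k_i$ or $p_h$ has, on its other side, a triangle whose opposite vertex is in $S$. Each vertex of $\Pi^\circ$ other than $o$ has a neighbour in $S$. Therefore
$$j\le\sum_ik_i+\sum_hp_h\le d(S),\qquad n(\sigma)\le d(S).\tag{1}$$

Let $w(\sigma)$ be the weight of $S$ after the edge $x_0x_j$ has been added so as to close a triangle at $o$. This edge has no endpoint in $S$, so it changes neither $c(S)$ nor $d(S)$. Define
$$E(z,f,w)=\sum_\sigma w(\sigma)\,z^{n(\sigma)}u^{j-1}\prod_{i=1}^j\Delta^{k_i-1}f\ \prod_hf_{p_h-2}.\tag{2}$$
Only finitely many shapes have given values of $n(\sigma)$ and $j$.

### 3.2 The equation

**Proposition 7.** *The series $T$ is the unique solution $f\in\mathbb C[[z,u]]$ of*
$$f=1+uf^2+\Psi-\Psi(0)f,\qquad \Psi=z\Delta f+E(z,f,w),\tag{3}$$
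*where $\Psi(0)$ is the value at $u=0$. Moreover $\sum_nZ_n(w)z^n=H(z,T,w)$, where*
$$H(z,f,w)=z^3f_1+\sum_{(\Pi,S)}w(S)\,z^{|\Pi|}\prod_{\text{holes }h}f_{p_h-2}.\tag{4}$$
*The sum is over rooted stars of connected sets meeting the boundary of a 3-disc, and $|\Pi|$ is the number of vertices.*

*Proof.* A *quasi-disc* of perimeter $p\ge2$ is obtained from a $(p+1)$-disc by joining the two boundary neighbours of $o$ with a new root edge, so that $o$ becomes inner. The new edge may be parallel to an old one.

Count quasi-discs together with a set $A$ of inner vertices, with weight $z^{i(M)}u^{p-2}w(A)$. Those with $o\notin A$ contribute $z\Delta T$. If $o\in A$, let $S$ be its component in $A$. The other vertices of $\Pi^\circ$ are adjacent to $S$, so they are not in $A$. Thus $A\setminus S$ is an arbitrary set of inner vertices of the discs glued to the shape. Summing over these discs gives $E(z,T,w)$, because
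$$\sum_{\ell\ge1}T_{k+\ell}u^\ell=u\,\Delta^{k-1}T.$$
So the series of quasi-discs is $\Psi$.

Now consider the inner triangle on the root edge of a $p$-disc with $p\ge3$. If its third vertex is on the boundary, the disc splits into two discs, and we obtain $uT^2$. Otherwise the disc is a simple quasi-disc.

A quasi-disc that is not simple splits, along the edge parallel to its root, into a quasi-disc of perimeter 2 and a $p$-disc. These contribute $\Psi(0)T$, which must be subtracted. All cuts are along edges joining boundary vertices, so the weights multiply. This proves (3).

Uniqueness follows by induction on the power of $z$ and then on the power of $u$, since every term of $\Psi$ has a factor $z$.

For (4), note that at most one component of $A$ meets the root triangle, and apply Lemma 6. $\square$

Put $s=1+\Psi(0)$. At $u=0$, equation (3) says $s(f_0-1)=0$. So if $s\ne0$, then $f_0=1$ and
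$$u^2f^2+(z-su)f+u-z+uE(z,f,w)=0.\tag{5}$$

### 3.3 The unperturbed solution

For $w=0$ the solution $T^0$ is classical [7, 22]. Let $\theta(z)$ be the series defined by $\theta=z/(1-\theta)^3$, and put
$$U=\theta(1-\theta)^2=\frac z{1-\theta},\qquad V=\frac{(1-\theta)^2}4.$$
Then $s=(1-\theta)(1+2\theta)$ and
$$Y:=2u^2T^0+z-su=(1-\theta)(U-u)\sqrt{1-u/V}.\tag{6}$$
In particular $T^0(z,U)=1/(1-\theta)$.

The series $T^0$ converges absolutely for $|z|\le z_c=27/256$ and $|u|\le u_c=9/64$. The series $\theta$ has positive coefficients and $\theta(z_c)=1/4$. Hence
$$|U|<u_c<|V|\qquad\text{for }|z|\le z_c,\ z\ne z_c.\tag{7}$$

Write $T_*=T^0(z_c,\cdot)=\sum_pa_pu^{p-2}$. At $z=z_c$ we have
$$s=s_c=9/8,\qquad U=V=u_c,\qquad Y=2(u_c-u)^{3/2},\qquad T_*(u_c)=4/3.$$
It follows that
$$a_p=[u^p](u_c-u)^{3/2}\asymp p^{-5/2}u_c^{-p},\qquad b_k:=(\Delta^{k-1}T_*)(u_c)\ge a_{k+1}.\tag{8}$$

## 4. An estimate on clusters

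Let $\mathbb E_p$ denote expectation when a $p$-disc $M$ has probability $z_c^{i(M)}/a_p$. This law is invariant under moving the root along the boundary.

**Proposition 8.** *There are $\lambda_0>1$ and $K$, depending only on $R$, such that for all $p\ge3$ and $m\ge1$,*
$$\mathbb E_p\sum_{\substack{S\ni o\text{ connected}\\ c(S)=m}}\lambda_0^{d(S)}\le K^m.$$

*Proof.* Let $\tau(S)$ be the number of inner triangles incident to $S$. Every vertex $v$ has $\deg v\le2\tau(\{v\})$, so $d(S)\le6\tau(S)$.

**Step 1: one vertex.** For $S=\{o\}$, the shapes are fans, indexed by $(k_1,\dots,k_j)$. Hence
$$\sum_{p\ge3}a_p\,\mathbb E_p\bigl[\beta^{\tau(\{o\})}\bigr]u^{p-2}=\sum_{j\ge1}B_\beta(u)^j,\qquad B_\beta(u)=\sum_{k,\ell\ge1}\beta^kz_c^{k-1}a_{k+\ell}u^\ell.$$
The left side is finite at $\beta=1$, $u=u_c$, so $B_1(u_c)<1$. Since $z_c/u_c=3/4$, estimate (8) and dominated convergence give $\beta>1$ such that
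$$B_\beta(u_c)<1,\qquad [u^\ell]B_\beta\le C\ell^{-5/2}u_c^{-\ell}.$$
In a composition of $\ell$ into $j$ parts, some part is at least $\ell/j$. Thus
$$[u^\ell]B_\beta^j\le Cj^{7/2}B_\beta(u_c)^{j-1}\ell^{-5/2}u_c^{-\ell}.$$
Sum over $j$ and use (8). This gives
$$K_1:=\sup_p\mathbb E_p\bigl[\beta^{\tau(\{o\})}\bigr]<\infty.$$

**Step 2: explorations.** An *exploration* starts with $S_1=\{o\}$. At each step it either stops or adds a neighbour $v$ of $S_i$. The decision is a deterministic function of the stars seen so far. By Lemma 6, conditionally on this history, the holes of $\mathrm{St}(S_i)$ are filled independently according to the laws above.

Suppose $v$ has $\ell\ge1$ neighbours in $S_i$. Counting the outer face, at most $2\ell+1$ faces at $v$ are incident to $S_i$. No edge borders two holes, so $v$ lies on at most $3\ell$ holes. Let $\operatorname{edg}(S)\le3|S|$ be the number of edges within $S$. By Step 1,
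$$\beta^{\tau(S_i)}K_1^{-1-3\operatorname{edg}(S_i)}$$
is a nonnegative supermartingale with mean at most 1.

The final set $S$ of any exploration therefore satisfies $\mathbb E_p[\beta^{d(S)/6}K_1^{-10|S|}]\le1$. By Jensen's inequality, there are absolute constants $\alpha>0$ and $L\ge1$ such that
$$\mathbb E_p\exp\bigl(x(d(S)-L|S|)\bigr)\le1\qquad(0\le x\le\alpha).\tag{9}$$

**Step 3: neighbourhoods.** Suppose an exploration ends with a set $S^{(0)}$ of size at most $k$. It can be continued so as to end with $S^{(j)}=N_j(S^{(0)})$. Put $d_j=d(S^{(j)})$ and $X_j=d_j-L|S^{(j)}|$. Since $|S^{(j)}|\le2d_{j-1}$, induction gives
$$d_R\le\sum_{j=0}^R(2L)^{R-j}X_j+(2L)^{R+1}k.$$
By Hölder's inequality and (9), there are $x>0$ and $K_2$, depending only on $R$, such that
$$\mathbb E_p\,e^{2xd_R}\le K_2^k.\tag{10}$$

**Step 4: summing over sets.** We encode a connected set $S_0\ni o$ of size $k$. Choose a spanning tree rooted at $o$. At each of its vertices, number the edges of $M$ in rotation order, starting from the parent edge, or from the root edge at $o$. Record the plane tree. For each child, record also the gap $g_i\ge1$ between the number of its edge and that of the preceding sibling, taken to be 0 if there is none. Then $\sum g_i\le d(S_0)$.

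Each code defines an exploration, which stops if an instruction is impossible or repeats a vertex. There are at most $4^k$ plane trees, so (10) gives
$$\mathbb E_p\sum_{|S_0|=k}e^{xd(N_R(S_0))}\le\sum_{\text{codes}}e^{-x\sum g_i}\,\mathbb E_p\,e^{2xd_R}\le4^k(e^x-1)^{1-k}K_2^k.$$

Finally, let $S\ni o$ be connected and a union of $m$ balls of radius at most $R$. Joining $o$ and the centres by short paths gives a connected set $S_0$ that contains them and has size at most $(2R+1)m$. We have $S\subseteq N_R(S_0)$. Each $S_0$ accounts for at most $(R+2)^{|S_0|}$ sets $S$, since it suffices to specify the centres and radii. The proposition follows with $\lambda_0=e^x$. $\square$

## 5. Proof of Theorem 1

### 5.1 Convergence

Put $\lambda=\lambda_0^{1/4}$. Choose $\varepsilon_1\in(0,1)$ with $e^{\varepsilon_1}\le\lambda$ and $K\varepsilon_1\le1/2$. We work in the Banach space of interactions with norm
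$$\|w\|=\sup|w(S)|\,\varepsilon_1^{-c(S)}e^{-\varepsilon_1d(S)}.$$
For $\varepsilon\le\varepsilon_1$, an $\varepsilon$-small interaction has norm at most $\varepsilon/\varepsilon_1$.

Suppose the factors in (2) are numbers, or elements of a Banach algebra, satisfying
$$|z|\le\lambda z_c,\qquad\|u\|\le\lambda u_c,\qquad\|\Delta^{k-1}f\|\le\lambda^kb_k,\qquad|f_{p-2}|\le\lambda^pa_p.\tag{11}$$
By (1), the sum of the norms of the terms in (2) is at most
$$\|w\|\sum_\sigma\varepsilon_1^{c(S)}\lambda_0^{d(S)}z_c^{n(\sigma)}u_c^{j-1}\prod_ib_{k_i}\prod_ha_{p_h}.$$
By the shape decomposition, this is a sum over pairs consisting of a disc and a set $S$. Proposition 8 bounds it by
$$\|w\|\,z_c\sum_{p\ge3}a_pu_c^{p-3}\sum_{m\ge1}(K\varepsilon_1)^m<\infty.$$
So (2) converges absolutely and uniformly under (11), for bounded $w$. The same holds for (4). There we use Proposition 8 with $p=3$ at each of the three boundary vertices, together with $|\Pi|\le2d(S)$ and $\sum p_h\le d(S)$.

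We apply this in two settings. Fix radii $u_c/\lambda<r_0<r<u_c$.

**Banach algebras.** Let $\mathcal A_\varrho$ be the algebra of series with $\|f\|_\varrho=\sum|f_j|\varrho^j<\infty$. It satisfies $\|\Delta^mf\|_\varrho\le\varrho^{-m}\|f\|_\varrho$. By (8) and $\lambda r>u_c$, there is $\eta_0>0$ such that, for all $k\ge1$ and $p\ge3$,
$$\eta_0r^{-k}\le(\lambda^k-1)b_k,\qquad\eta_0r^{-p}\le(\lambda^p-1)a_p.$$
Let $\varrho\in\{r,u_c\}$. Then (11) holds whenever $|z|<\lambda z_c$ and $f$ is within $\eta_0$, in $\mathcal A_\varrho$, of a series whose coefficients are dominated in modulus by those of $T_*$. On this open set, $E$ and $H$ are holomorphic in $(z,f,w)$, with values in $\mathcal A_\varrho$ and $\mathbb C$ respectively.

**A scalar version.** Define $\widehat E(u,y;z,f,w)$ by replacing each factor $\Delta^mf$ in (2) with
$$\widehat\Delta_m=u^{-m}\Bigl(y-\sum_{i<m}f_iu^i\Bigr).$$
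If $f$ converges at $u$ and $y=f(u)$, this is the value of $\Delta^mf$ at $u$.

Fix $u_0$ with $r_0<|u_0|\le u_c$. We claim that $\widehat E$ is holomorphic for $(u,y,z,f)$ near $(u_0,T_*(u_0),z_c,T_*)$, where $f$ need only be close to $T_*$ **in $\mathcal A_r$**.

For $|u|\ge r_0$ we have $|\widehat\Delta_m|\le r_0^{-m}(|y|+\|f\|_r)$. Since $\lambda r_0>u_c$, this gives $|\widehat\Delta_{k-1}|\le\lambda^kb_k$ for all large $k$. For the finitely many other $k$, the same bound holds by continuity, because $|\widehat\Delta_{k-1}|\le b_k$ at the base point. So (11) holds, and the claim follows.

### 5.2 Away from the critical point

**Lemma 9.** *For $|z|\le z_c$ with $z\ne z_c$, the linearisation of (3) in $f$, at $w=0$ and $f=T^0(z,\cdot)$, is invertible on $\mathcal A_{u_c}$.*

*Proof.* Given $h\in\mathcal A_{u_c}$, we must solve
$$(s-2uf)g-z\Delta g+zg_1f=h.$$
At $z=0$ the left side is $\sqrt{1-4u}\,g$, and the claim is clear.

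Let $z\ne0$. Evaluating at $u=0$ gives $g_0=h_0/s$. Multiplying the equation by $-u$ gives
$$Yg=zg_0+zg_1uf-uh.\tag{12}$$
Since $zUf(U)\ne0$, there is exactly one value of $g_1$ for which the right side vanishes at $u=U$.

With these values of $g_0$ and $g_1$, the right side is divisible by $Y$ in $\mathcal A_{u_c}$. This follows from (6), (7), and the identity
$$\frac{k(u)-k(U)}{u-U}=\sum_{m\ge1}U^{m-1}\Delta^mk\qquad(k\in\mathcal A_{u_c}).$$
Since $Y=z-su+O(u^2)$, the first two coefficients of the quotient are the prescribed $g_0$ and $g_1$. So the solution exists and is unique. $\square$

Let $\eta>0$ be small. The map $z\mapsto T^0(z,\cdot)\in\mathcal A_{u_c}$ is continuous on the compact set $\{|z|\le z_c,\ |z-z_c|\ge\eta\}$. Apply the holomorphic implicit function theorem along this set. We obtain $z_+\in(z_c,z_c+\eta)$ and, for small $w$, a bounded holomorphic solution $f^{\rm out}(z,w)\in\mathcal A_{u_c}$ of (3) on
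$$\Omega=\{|z|<z_+,\ |z-z_c|>\eta\}.$$
By the uniqueness in Proposition 7, its Taylor series at $z=0$ is $T$.

### 5.3 Near the critical point

We now treat $s$ as a free parameter in (5), and work in $\mathcal A_r$. At $(z,s,w,f)=(z_c,s_c,0,T_*)$, the derivative of (5) in $f$ is multiplication by $2(u_c-u)^{3/2}$. This is invertible in $\mathcal A_r$ because $r<u_c$. Hence (5) has a locally unique holomorphic solution $\varphi(z,s,w)\in\mathcal A_r$.

Define the scalar function
$$F(u,y;z,s,w)=u^2y^2+(z-su)y+u-z+u\,\widehat E\bigl(u,y;z,\varphi(z,s,w),w\bigr).$$
By §5.1 it is holomorphic in a full neighbourhood of $(u_c,4/3;z_c,s_c,0)$. At the base parameters,
$$F=u^2\Bigl[\Bigl(y-\frac{s_cu-z_c}{2u^2}\Bigr)^2+\frac{(u-u_c)^3}{u^4}\Bigr].$$

Apply Weierstrass preparation in $y$, complete the square, and apply preparation in $u$ to the remaining term. Banach parameters cause no difficulty, since the power sums of the zeros are given by contour integrals. Locally, $F=0$ is then equivalent to
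$$(y-y_0(u))^2=-\chi(u)^2\bigl[(u-\mu)^3+P(u-\mu)+Q\bigr].\tag{13}$$
Here $\chi$ does not vanish, and $y_0,\chi,\mu,P,Q$ depend holomorphically on $(z,s,w)$.

For $w=0$ we have $y_0=(su-z)/(2u^2)$ and $\chi=u^{-2}$, and the cubic is
$$u^2(u-z)-\tfrac14(z-su)^2.$$
At the base point, $dQ$ and $dP$ are the differentials of the value and of the $u$-derivative of this cubic at $u_c$. This gives
$$dQ=\frac{27}{4096}\Bigl(dz-\frac9{16}ds\Bigr),\qquad dP=\frac9{32}\Bigl(dz-\frac38ds\Bigr).$$
These forms are independent, so $(P,Q,w)$ are local coordinates. In these coordinates, $\partial z/\partial P=32/3$ at the base point.

The cubic has a multiple root exactly when
$$P=-3t^2,\qquad Q=-2t^3\tag{14}$$
for some $t$. It then equals $(u-\mu+t)^2(u-\mu-2t)$. Along (14),
$$z=\rho(w)-\alpha(w)t^2+O(t^3),$$
where $\rho$ and $\alpha$ are holomorphic, $\rho(0)=z_c$ and $\alpha(0)=32$.

We can therefore replace $t$ by a holomorphic coordinate $\xi=\xi(t,w)$ satisfying
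$$\xi^2=1-z/\rho(w),\qquad\partial_t\xi(0,0)>0.$$
Take for $\xi$ the principal square root. This determines $t$ and $s$ as functions of $(z,w)$. We obtain a holomorphic function
$$f^{\rm in}(z,w)=\varphi(z,s,w)\quad\text{on}\quad\{|z-z_c|<2\eta\}\setminus\rho(w)[1,\infty),$$
provided $\eta$ and $\|w\|$ are small.

### 5.4 Matching the two solutions

We must show that the combinatorial solution satisfies (14). Put $z_1=z_c-3\eta/2$. As $\eta\to0$, the unperturbed quantities at $z_1$ satisfy
$$T^0\to T_*,\qquad s\to s_c,\qquad U\uparrow u_c,\qquad T^0(z_1,U)\to4/3,\qquad t_1:=\tfrac13(V-U)\downarrow0.$$
Fix $\eta$ so small that they all lie in the neighbourhoods used in §5.3. Then construct $f^{\rm out}$ with this $\eta$.

Let $(z,w)$ be close to $(z_1,0)$. Put $f=f^{\rm out}(z,w)$ and $s=1+\Psi(0)$. Then $f$ satisfies (5), so local uniqueness in $\mathcal A_r$ gives $f=\varphi(z,s,w)$.

But $f$ also belongs to $\mathcal A_{u_c}$. Hence $y=f(u)$ satisfies $F=0$, and so (13), for $u$ near $U(z_1)$.

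At $(z_1,0)$, the function $f-y_0=Y/(2u^2)$ has a simple zero at $U(z_1)$. By Rouché's theorem, $f-y_0$ has a nearby zero $u_1$ for all nearby $(z,w)$. By (13), $u_1$ is a multiple root of the cubic. So (14) holds with $t=\mu-u_1$.

This $t$ is close to $t_1>0$, so $\xi(t,w)$ is the principal square root. Thus $f^{\rm out}=f^{\rm in}$ near $z_1$.

The overlap $\{|z|<z_+,\ \eta<|z-z_c|<2\eta\}$ of the two domains is connected, and it avoids the slit when $w$ is small. So the two solutions agree on all of it. Together they continue $T$, as an $\mathcal A_r$-valued function, to
$$\{|z|<z_+\}\setminus\rho(w)[1,\infty).$$

### 5.5 Coefficients

On this slit disc, $\sum Z_n(w)z^n=H(z,T,w)$ is holomorphic and bounded, uniformly in small $w$. Near $\rho(w)$ it is a holomorphic function of $(P,Q,w)$, restricted to (14). Its expansion in $\xi=\sqrt{1-z/\rho(w)}$ therefore has no linear term:
$$\sum_nZ_n(w)z^n=h_0(w)+h_2(w)\xi^2+h_3(w)\xi^3+h_4(w)\xi^4+O(\xi^5).$$
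The coefficients are holomorphic and the remainder is uniform. Singularity analysis [14, Chapter VI] gives, uniformly in $w$,
$$Z_n(w)=\rho(w)^{-n}\Bigl(\frac{3h_3(w)}{4\sqrt\pi}\,n^{-5/2}+O(n^{-7/2})\Bigr).$$
Tutte's asymptotic formula shows that $h_3(0)>0$. So $h_3$ stays bounded away from zero for small $w$. This proves Theorem 1. $\square$

## 6. Proof of Theorem 2

For real parameters, all the functions constructed above are real on the real axis, by uniqueness. In particular $C(w)$ and $\rho(w)$ are positive.

Let $g_x$ be a local function that depends holomorphically on a small complex parameter $x$, with $g_0=0$. Suppose it satisfies the hypothesis of Lemma 5(a) or (b) with $\gamma$ small enough. By Lemma 5(d), the weight $W(M)\prod_v(1+g_x(M,v))$ comes from an interaction $w_x$ covered by Theorem 1, provided $\varepsilon$ is small enough in terms of $R$.

The map $x\mapsto w_x$ is bounded and holomorphic in each coordinate, so it is holomorphic in norm. Theorem 1 gives, uniformly near $x=0$,
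$$\mathbb E\prod_v\bigl(1+g_x(M_n,v)\bigr)=\frac{Z_n(w_x)}{Z_n(w)}=\exp\bigl(n\Lambda(x)+\Lambda_1(x)+O(1/n)\bigr).\tag{15}$$
Here $\Lambda$ and $\Lambda_1$ are holomorphic and vanish at 0. By Cauchy's estimates, (15) may be differentiated at 0.

**Part 1.** Fix any radius $R'$ and any isomorphism type of $(\mathrm{St}(N_{R'}(v)),v)$. Let $g_x$ be $x$ times the indicator of that type, so that Lemma 5(b) applies. Differentiating (15) shows that the probability of this type at a uniform vertex converges.

For tightness, take $g_x=xe^{\gamma\deg v}$ with $\gamma$ small. Differentiating (15) gives
$$\mathbb E\sum_ve^{\gamma\deg v}=O(n).\tag{16}$$
Every vertex set $A$ satisfies $|N_1(A)|\le2d(A)\le2\bigl(|A|\sum_v\deg^2v\bigr)^{1/2}$. Hence, also for random $A$,
$$\mathbb E|N_1(A)|/n\le C\,(\mathbb E|A|/n)^{1/2}.$$
Iterate this, starting from $A=\{v:\deg v>L\}$. The probability that a uniform vertex is within a given distance of $A$ tends to 0 as $L\to\infty$, uniformly in $n$. This proves tightness, and hence convergence.

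The limit is infinite because the $M_n$ are connected and their sizes tend to infinity. By (16), its root degree has an exponential tail. Gurel-Gurevich and Nachmias [17] proved that every distributional limit of finite planar graphs with this property is almost surely recurrent.

**Part 2.** Take $g_x=e^{x\psi}-1$. If $|x\psi|\le\gamma^2\deg v$ and $\gamma\le1$, then $|g_x|\le\gamma e^{2\gamma\deg v}$. So Lemma 5(a) applies for small $x$. Setting $x=i\vartheta/\sqrt n$ in (15) proves convergence of the characteristic functions, with $m=\Lambda'(0)$ and $\sigma^2=\Lambda''(0)$.

**Part 3.** Take parameters on the curve (14), with $t\ge0$ small. We first continue $\varphi$ in the variable $u$. Fix $r_1\in(r_0,r)$ and a small $\eta'>0$.

On the compact set $\{r_1\le|u|\le u_c,\ |u-u_c|\ge\eta'\}$, the function $F$ is holomorphic near the graph of $T_*$, by §5.1. At the base parameters, $\partial_yF=2(u_c-u)^{3/2}\ne0$ on that graph. So $F=0$ has a unique solution close to $T_*$ on a fixed neighbourhood of this set. It agrees with $\varphi$ where $|u|<r$.

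For $|u-u_c|<2\eta'$, equation (13) has the solution
$$y=y_0(u)+\chi(u)(\mu-t-u)\sqrt{b-u},\qquad b=\mu+2t.$$
This tends to $T_*$ as $(t,w)\to0$, so it agrees with the previous solution on their overlap. Thus $\varphi$ extends, with a uniform bound, to $\{|u|\le u_+\}\setminus[b,\infty)$ for some fixed $u_+>u_c$.

For $t>0$, the coefficient $\varphi_{p-2}$ equals $T_p(z)$ by §5.4. This remains true at $t=0$ by monotone convergence. Cauchy's formula gives
$$T_p(z)=\frac1\pi\int_b^{u_+}\chi(u)(u-b+3t)\sqrt{u-b}\;u^{1-p}\,du+O(u_+^{-p}).$$
For $t=O(1/p)$, the substitution $u=b(1+v/p)$ and dominated convergence yield
$$T_p(z)=C'(w)\,p^{-5/2}b^{-p}\Bigl(1+\frac{2tp}b\Bigr)(1+o(1)),\qquad C'(w)>0.$$

Now let $z=\rho(w)e^{-x/p^2}$ with $x>0$. Then $t$ is asymptotic to a positive constant times $\sqrt x/p$. Since $\mu$ is holomorphic in $(P,Q,w)$, we have $b=\mu|_{t=0}+2t+O(t^2)$. Hence, for some $\kappa>0$,
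$$\frac{T_p(\rho e^{-x/p^2})}{T_p(\rho)}\longrightarrow\bigl(1+\sqrt{2\kappa x}\bigr)e^{-\sqrt{2\kappa x}}.$$
This is the Laplace transform of $\kappa$ times a variable with the stated density. $\square$

## 7. Proof of Theorem 3

Take $R=0$ and $g(M,v)=-\mathbf 1\{\deg v>D\}$. For any $\gamma>0$, the hypothesis of Lemma 5(a) holds once $\gamma e^{\gamma D}\ge1$. So the corresponding interaction is $\varepsilon$-small for any given $\varepsilon$ when $D$ is large. Theorems 1 and 2 give the rooted count, the limit $\gamma_D\to256/27$, and local convergence under the uniform law on rooted triangulations.

To pass to isomorphism classes we need the following known fact. We include a proof by the method of Richmond and Wormald [20].

**Lemma 10.** *Among all rooted triangulations with $n$ vertices, the proportion whose underlying graph has a nontrivial automorphism is exponentially small.*

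*Proof.* Call a 3-cycle *special* if exactly two vertices lie on one side of it. These two vertices have degrees 3 and 4, and that side can be filled in three ways, which are permuted by rotation. In a simple planar map, 3-cycles do not cross. So for large $n$ the small sides of special cycles are disjoint.

Let $X$ be the number of special cycles. Counting them at their inner vertex of degree 3 expresses $X$ as the sum of a bounded local function of range 1. Inserting two vertices into a non-root face shows that
$$\mathbb EX\ge(2n-9)Z_{n-2}(0)/Z_n(0),$$
which is of order $n$. By (15) with $R=1$ and $w=0$, and Chernoff's bound, there is $\delta>0$ such that $X\ge\delta n$ except with exponentially small probability.

We may work with labelled triangulations, which induce the same law on isomorphism classes. Rotating the filling of each special cycle independently and uniformly preserves this law. It also preserves the set of special cycles.

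A nontrivial automorphism of the result restricts to a nontrivial automorphism of the triangulation obtained by emptying the special cycles. The latter has at most $12n$ automorphisms. Fix a nontrivial one. If it maps a special face to itself, it permutes the three corners nontrivially, so it preserves at most one filling of that face. On a longer orbit of special faces, one filling determines the others. So it extends to the filled map with probability at most $3^{-X/2}$. A union bound completes the proof. $\square$

Since $\gamma_D\to256/27$, Lemma 10 shows that for large $D$ symmetric triangulations are also exponentially rare among those of maximum degree at most $D$. This holds whether we count rooted maps or isomorphism classes, as the two counts differ by a factor $O(n)$.

By Whitney's theorem, each asymmetric class has exactly $4(3n-6)$ rooted versions. This gives the unrooted count. It also shows that the two laws on isomorphism classes have total variation distance tending to 0, so they have the same local limit. $\square$

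## 8. Proof of Proposition 4

Euler's formula gives $\sum_v(6-\deg v)=12$. So $[y^4]Z$ counts triangulations with four vertices of degree 3 and all others of degree 6. We use their classical description [16, 21].

The double cover branched at the four exceptional vertices is a flat torus tiled by equilateral triangles. Its deck involution is $x\mapsto-x$, and the fixed points are vertices. So the triangulation is $(\mathbb C/2\Gamma)/\pm1$, where $\Gamma$ is a sublattice of the triangular lattice $\mathbb L$. If $\Gamma$ has index $N$, the triangulation has $2N+2$ vertices.

Conversely, this quotient is simple whenever $\Gamma$ contains no unit vector. There are no loops, because no unit vector lies in $2\mathbb L$. Suppose the edges from $x$ to $x+e$ and from $x$ to $x+e'$, with $e\ne e'$, have the same endpoints in the quotient. Then $e-e'$ or $2x+e+e'$ lies in $2\Gamma$, and either forces $e'=-e$. In the first case $e\in\Gamma$. In the second case $x\in\Gamma$, and the involution identifies the two edges.

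There are $\sigma_1(N)=\sum_{k\mid N}k$ sublattices of index $N$, and at most three of them contain a unit vector. Each triangulation arises from at most six sublattices and has at most 24 automorphisms. Hence
$$h_N:=[z^{2N+2}y^4]Z\asymp N\sigma_1(N)\qquad(N\to\infty).$$
So $h_N/N^2$ is unbounded and is $O(\log N)$. Therefore $h_N$ is not eventually a quasi-polynomial.

By the Pólya–Carlson theorem [8], an integer power series that converges in the unit disc either has the unit circle as a natural boundary, or is rational with poles only at roots of unity. Thus $\sum h_Nx^N$ has a natural boundary and is not D-finite. D-finiteness is preserved by extracting the coefficient of $y^4$. So $Z(z,y)$ is not D-finite, and in particular is not algebraic.

Finally, let $y_0$ be transcendental, and suppose that $Z(z,y_0)$ is algebraic over $\mathbb C(z)$. By linear algebra, it satisfies a polynomial equation with coefficients in $\mathbb Q(y_0)$. Since $\mathbb Q(y_0)\cong\mathbb Q(y)$, the series $Z(z,y)$ would be algebraic, a contradiction. $\square$

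Theorem 1 applies to $Z(z,y_0)$ for all $y_0$ near 1, so it covers series that are provably transcendental.
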